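\documentclass{amsart}
\usepackage{amssymb,amsmath,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\Zp}{\mathbb Z_p}
\newcommand{\Ql}{\mathbb Q_\ell}
\newcommand{\Zl}{\mathbb Z_\ell}
\newcommand{\R}{\mathrm R}
\newcommand{\RG}{\mathrm R\Gamma}
\newcommand{\HH}{\mathrm H}
\newcommand{\FF}{\mathcal F}
\newcommand{\GG}{\mathcal G}
\newcommand{\LL}{\mathcal L}
\newcommand{\OO}{\mathcal O}
\newcommand{\DD}{\mathcal D}
\newcommand{\BB}{\mathbb B}
\newcommand{\PP}{\mathbb P}
\newcommand{\new}{\mathrm{new}}

\begin{document}

\title{Stationary phase for $\ell$-adic sheaves on $p$-adic analytic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a stationary phase theorem for quasi-compact separated $p$-adic rigid spaces of any dimension. The $\ell$-adic cohomology of a Zariski-constructible complex, twisted by a character of large order of a $\Zp$-cover, is concentrated near the critical locus of the Hodge--Tate form of the cover. For a local system on a smooth space and a form with isolated zeros, its dimension is the rank times the number of zeros, with no boundary term. We deduce generic vanishing for perverse sheaves on abeloid varieties, and the weight-monodromy property for the new part of the cohomology in $\Zp$-towers whose form has simple zeros.
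\end{abstract}

\maketitle

\section{Introduction}

In \cite{huber-swan}, R. Huber proves a Grothendieck--Ogg--Shafarevich formula for rigid analytic curves. Over a complete algebraically closed extension $C$ of $\Qp$, and for a prime $\ell\neq p$, it gives the Euler characteristic of an $\ell$-adic local system on an affinoid curve in terms of Swan conductors at the boundary. L. Ramero \cite{ramero} had earlier constructed a Fourier transform over $C$, with a kernel coming from the $p$-adic logarithm, and proved a stationary phase principle for it on the line. These results raise the problem of computing the cohomology of wildly ramified sheaves on rigid spaces of dimension greater than one. As far as we know, it has remained open even for the characters of a $\Zp$-cover of a smooth affinoid.

More recently, B. Bhatt and D. Hansen \cite{bh} have developed the theory of Zariski-constructible and perverse sheaves on rigid spaces, so one can also ask for the generic vanishing theorem there. This theorem is known for complex abelian varieties \cite{kw} and for compact complex tori \cite{bss}, and it implies the inequality $\chi\geq0$ of \cite{fk}. The proof for complex tori uses the Stein universal cover, which a general abeloid variety (a connected smooth proper rigid group) does not have.

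In this article we solve the first problem for twists by characters of large order, in every dimension, and deduce an answer to the second. A $\Zp$-cover of a smooth quasi-compact separated space $X$ of dimension $d$ has a Hodge--Tate form $\omega\in\HH^0(X,\Omega^1)$. If the zeros of $\omega$ are isolated and $\LL$ is a character of the cover of large order, we show that $\HH^i(X,\LL)=0$ for $i\neq d$ and
$$
\dim\HH^d(X,\LL)=\sum_{\omega(x)=0}\mu_x(\omega),
$$
where $\mu_x(\omega)$ is the length at $x$ of the zero scheme of $\omega$. Nothing is assumed about the boundary or the reduction of $X$. The underlying localization and vanishing statements hold for singular spaces, arbitrary perverse sheaves and critical loci of any dimension.

For curves, the link between the zeros of $\omega$ and the reduction of the covers appears in the work of E. Lepage \cite{lepage}. The statement is also analogous to G. Laumon's stationary phase principle \cite{laumon}, and to the vanishing theorem of M. Green and R. Lazarsfeld \cite{green} on compact K\"ahler manifolds. Our proof uses no ramification theory. It rests on the fact that a vector field on an affinoid can be integrated for a short time without leaving the affinoid. We combine this with three classical devices: the translation argument for character sheaves \cite{deligne-trig}, the use of Artin vanishing together with its dual \cite{gabber}, and the computation of a local term from a global Euler characteristic, as in P. Deligne's proof of the Milnor formula \cite{deligne-milnor}.

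\section{Hodge--Tate forms and critical loci}

Fix $C$ and $\ell$ as above. By a \emph{compact space} we mean a quasi-compact separated rigid space over $C$, viewed as a Berkovich space. A \emph{compact domain} in it is a finite union of affinoid subdomains. Smoothness is meant in the rigid sense, so a boundary is allowed. All radii lie in $|C^\times|$. The closed and open unit polydiscs of dimension $m$ are denoted by $\BB^m$ and $\BB^m_\circ$.

Let $\Lambda=\bar{\mathbb F}_\ell$. Every sheaf of $\Lambda$-modules below is defined over a finite subfield. The \'etale cohomology theories of V. Berkovich and Huber agree for the sheaves that we consider \cite[\S8.3]{huber-book}. In particular, a finite covering by compact domains has a \v Cech spectral sequence. We will use the following results.

\begin{enumerate}
\item[(A)] The stalk of $\R f_!\FF$ at a geometric point is the cohomology with compact support of the geometric fibre. A closed disc $D$ has $\RG(D,\Lambda)=\Lambda$. Poincar\'e duality holds on smooth spaces without boundary, and the K\"unneth formula holds for cohomology with compact support \cite[\S\S5--7]{berkovich}.
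\item[(B)] The category $\DD^b_{zc}(X)$ of bounded Zariski-constructible complexes is stable under proper direct images and under Verdier duality $\mathbb D$. Call $\FF$ \emph{perverse} if the $i$-th cohomology sheaves of $\FF$ and $\mathbb D\FF$ are supported in dimension $\leq-i$ for all $i$. Perversity is preserved by restriction to domains, tensor product with local systems, finite direct images and extension of $C$ \cite[\S\S3--4]{bh}.
\item[(C)] For compact $X$, the sheaves $f_\ast\Lambda$ with $f:X'\to X$ finite generate $\DD^b_{zc}(X)$ as a thick subcategory, and its objects have finite-dimensional cohomology \cite[\S3]{bh}, \cite[\S6.1]{huber-book}.
\item[(D)] A Zariski-constructible sheaf on an affinoid has no cohomology in degrees above the dimension of its support \cite[Theorem 7.3]{bm}, \cite{hansen}. Hence a perverse sheaf on an affinoid has no cohomology in positive degrees.
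\end{enumerate}

For compact $X$, put $\HH^1(X,\Qp)=(\varprojlim\HH^1(X,\mathbb Z/p^n))\otimes\mathbb Q$. Fix an injective character $\Qp/\Zp\to\Lambda^\times$. Every $c\in\HH^1(X,\Qp)$ then defines, through its image in $\HH^1(X,\Qp/\Zp)$, a local system $\LL_c$ of rank one. If $c$ is the class of a $\Zp$-torsor, $\LL_{p^{-n}c}$ comes from a faithful character of its $n$-th layer.

Fix also an isomorphism $\Zp(1)\cong\Zp$. A unit $u$ on $X$ has a Kummer class $[u]\in\HH^1(X,\Zp)$, and we get a $\Qp$-linear map
$$
\kappa:\OO(X)\to\HH^1(X,\Qp),\qquad\kappa(f)=p^{-m}[\exp(p^mf)]\quad(m\gg0).
$$

For smooth $X$ there is a $\Qp$-linear \emph{Hodge--Tate map}
$$
\HH^1(X,\Qp)\to\HH^0(X,\Omega^1),\qquad c\mapsto\omega_c,
$$
obtained from the isomorphism $\R^1\nu_\ast\widehat\OO(1)\cong\Omega^1$ of \cite[Proposition 3.23, Lemma 3.24]{scholze-survey}. It commutes with pull-backs and with extension of $C$, and it sends $[u]$ to $du/u$. So $\omega_{\kappa(f)}=df$. If $X$ is also proper, then $\HH^1(X,\Zp)$ is free of finite rank and the forms $\omega_c$ span $\HH^0(X,\Omega^1)$ over $C$, by the degeneration of the Hodge--Tate spectral sequence \cite[Theorem 13.3]{bms}.

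\begin{defn}
Let $X$ be compact, and let $h:Y\to X$ be a proper morphism with $Y$ smooth, not necessarily equidimensional. We denote by $\DD_h\subseteq\DD^b_{zc}(X)$ the thick subcategory generated by the complexes $\R(h_{|Y'})_\ast\Lambda$, where $Y'$ runs through the connected components of $Y$. The \emph{critical locus} $Z_h(c)$ of a class $c\in\HH^1(X,\Qp)$ is the image under $h$ of the zero locus of $\omega_{h^\ast c}$.
\end{defn}

Isolated points of $Y$ count as zeros. The critical locus is Zariski closed, since $h$ is proper.

Every $\FF\in\DD^b_{zc}(X)$ lies in some $\DD_h$. To see this, use induction on the dimension of the support. By (C), applied to the support, we may take $\FF=f_\ast\Lambda$ with $f:X'\to X$ finite and $X'$ reduced. For a resolution of singularities $\pi:Y\to X'$ \cite{temkin}, the cone of $f_\ast\Lambda\to\R(f\pi)_\ast\Lambda$ has a support of smaller dimension, as required.

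If $X$ is smooth and $\FF$ is a local system, we can take $h$ finite \'etale and surjective, and then $Z_h(c)$ is just the zero locus of $\omega_c$. Indeed, on each component of $X$ let $h$ be the cover defined by an $\ell$-Sylow subgroup of the monodromy group. Then $h^\ast\FF$ is unipotent, and $\FF$ is a direct summand of $h_\ast h^\ast\FF$.

We can now state the stationary phase theorem.

\begin{thm}\label{main}
Let $X$ be a compact space, $h:Y\to X$ as above, $E\subseteq\HH^1(X,\Qp)$ a finite-dimensional subspace and $c\in E$. Let $T$ be a compact domain which is a neighbourhood of $Z=Z_h(c)$. There are an integer $n_0$ and a neighbourhood $U$ of $c$ in $E$ such that, for every $b\in\bigcup_{n\geq n_0}p^{-n}U$ and every $\FF\in\DD_h$:
\begin{enumerate}
\item The restriction map $\RG(X,\FF\otimes\LL_b)\to\RG(T,\FF\otimes\LL_b)$ is an isomorphism.
\item If $\FF$ is perverse, then $\HH^i(X,\FF\otimes\LL_b)=0$ for $|i|>\dim Z$.
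\end{enumerate}
Moreover, suppose that $X$ is smooth of pure dimension $d\geq1$ and that $\omega_c$ has finitely many zeros. Then for every local system $\FF$ of rank $\rho$ and all large $n$, the cohomology of $\FF\otimes\LL_{p^{-n}c}$ is concentrated in degree $d$, and
\begin{equation}\label{formula}
\dim\HH^d(X,\FF\otimes\LL_{p^{-n}c})=\rho\sum_{\omega_c(x)=0}\mu_x(\omega_c).
\end{equation}
\end{thm}

If $Z$ is empty, all the cohomology vanishes. The bound in (2) cannot be improved, as one sees by multiplying $X$ by a projective space. For $X=\BB^d$ and $c=\kappa(f)$, formula \eqref{formula} counts the critical points of $f$ in the polydisc, whatever the reduction of $f$ may be.

The theorem is asymptotic, and says nothing about characters of small order. We also leave open whether $Z_h(c)$ can be replaced by the intersection of the graph of $\omega_c$ with a singular support of $\FF$.

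\section{Proof of the main theorem}

We begin with polydiscs. Given $E$ and $c$, we will say that a property holds \emph{for large $b$} if it holds on a set $\bigcup_{n\geq n_0}p^{-n}U$ as in theorem \ref{main}. Finitely many such properties hold simultaneously for large $b$.

\begin{lem}\label{poincare}
Let $P$ be the closed polydisc of radius $r$ and $c\in\HH^1(P,\Qp)$. On the polydisc $P'$ of radius $|p|^2r$ we have $c=\kappa(f)$, where $f(0)=0$ and $df=\omega_c$.
\end{lem}

\begin{proof}
We may assume that $c\in\HH^1(P,\Zp)$. Since $\mathrm{Pic}(P)=0$, the class $c$ modulo $p^n$ is the Kummer class of a unit $u_n$ with $u_n(0)=1$. Take $u_0=1$, and write $u_{n+1}=u_nv_n^{p^n}$ with $v_n(0)=1$. Being a unit, $v_n$ satisfies $|v_n-1|<1$ on $P$, so $|v_n-1|\leq|p|^2$ on $P'$. Hence $f=\sum_np^n\log v_n$ converges on $P'$, and for every $n$
$$
\exp(f)=u_n\cdot\exp\Big(\sum_{m\geq n}p^{m-n}\log v_m\Big)^{p^n}.
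$$
Thus $c=[\exp(f)]=\kappa(f)$ on $P'$.
\end{proof}

\begin{lem}\label{disc}
Let $D$ be the closed disc $|t|\leq r$, and let $\lambda\in C$ satisfy $|\lambda|r\geq1$. Then $\RG(D,\LL_{\kappa(\lambda t)})=0$.
\end{lem}

\begin{proof}
Choose $m$ such that $\delta=|p^m\lambda|r\leq|p|^2$. The unit $u=\exp(p^m\lambda t)$ identifies $D$ with the disc $|u-1|\leq\delta$. So the cover $y^{p^m}=u$ of $D$ is the subset $\{|y^{p^m}-1|\leq\delta\}$ of the line, which is a disjoint union of closed discs. Our sheaf is a direct summand of the direct image of $\Lambda$ from this cover, so it has no cohomology in positive degrees.

It has a non-zero section only if $u$ has a $p^m$-th root on $D$. Such a root would be a constant multiple of the series $\exp(\lambda t)$, which does not converge on $D$.
\end{proof}

The next proposition is the main step.

\begin{prop}\label{nozeros}
Let $Y$ be a smooth compact space, and suppose that $\omega_c$ has no zeros on $Y$. Then $\RG(Y,\LL_b)=0$ for large $b$.
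\end{prop}

\begin{proof}
By the \v Cech spectral sequence we may assume that $Y$ is affinoid. There is then a vector field $\xi$ on $Y$ with $\langle\omega_c,\xi\rangle=1$. Let $U$ be the set of $c'\in E$ such that $\langle\omega_{c'},\xi\rangle-1$ has supremum norm less than $1$. It is a neighbourhood of $c$, since $E$ is finite-dimensional.

The derivation $\xi$ is a bounded operator on $\OO(Y)$. So for a small enough closed disc $D_r$, of radius $r$, the formula
$$
a^\ast g=\sum_{i\geq0}\frac{t^i}{i!}\,\xi^i(g)
$$
defines a morphism $a:D_r\times Y\to Y$, and $\partial_t\circ a^\ast=a^\ast\circ\xi$. Let $D\subset D_r$ be the disc of radius $r'=|p|^2r$, and let $\pi:D\times Y\to Y$ be the projection. The map $\alpha(t,y)=(t,a(t,y))$ is an automorphism of $D\times Y$, whose inverse is defined in the same way by $-\xi$. Since $a=\pi\circ\alpha$, (A) gives
\begin{equation}\label{shear}
\RG(Y,\LL_b)\cong\RG(D\times Y,\pi^\ast\LL_b)\cong\RG(D\times Y,a^\ast\LL_b)\cong\RG(Y,\R\pi_\ast a^\ast\LL_b).
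\end{equation}

Let $b=p^{-n}c'$, with $c'\in U$ and $|p|^n\leq r'$. We claim that $\R\pi_\ast a^\ast\LL_b=0$. Let $y$ be a geometric point of $Y$, with values in a complete algebraically closed field $C'$, and let $a_y:D_{r,C'}\to Y_{C'}$ be the map $t\mapsto a(t,y)$. Then
$$
a_y^\ast\omega_{c'}=a_y^\ast\langle\omega_{c'},\xi\rangle\,dt=\Big(1+\sum_{i\geq0}e_it^i\Big)dt,\qquad|e_i|r^i<1.
$$
By lemma \ref{poincare} over $C'$, on $D_{C'}$ we have $a_y^\ast c'=\kappa(f)$, where
$$
f=t+\sum_{i\geq0}\frac{e_i}{i+1}\,t^{i+1}.
$$
Now $|e_i/(i+1)|\,r'^{\,i}<|p^{2i}/(i+1)|\leq1$, so $f$ is an automorphism of the disc $D_{C'}$. In the coordinate $f$, lemma \ref{disc} with $\lambda=p^{-n}$ shows that $\RG(D_{C'},a_y^\ast\LL_b)=0$. By (A) this is the stalk of $\R\pi_\ast a^\ast\LL_b$ at $y$. The claim follows, and \eqref{shear} finishes the proof.
\end{proof}

\begin{prop}\label{localization}
In the situation of theorem \ref{main}, let $W\subseteq X$ be a compact domain disjoint from $Z$. For large $b$, we have $\RG(W,\FF\otimes\LL_b)=0$ for all $\FF\in\DD_h$. Furthermore, statement (1) of the theorem holds.
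\end{prop}

\begin{proof}
By proposition \ref{nozeros}, $\RG(h^{-1}(W),h^\ast\LL_b)=0$ for large $b$. For such $b$, the complexes $\FF$ with $\RG(W,\FF\otimes\LL_b)=0$ form a thick subcategory. It contains the generators of $\DD_h$, by the projection formula. This proves the first assertion.

Cover $X$ by finitely many affinoids $X_k$, and let $z_{k1},z_{k2},\ldots$ be finitely many equations for $Z\cap X_k$. By compactness, for small $\epsilon$ all the sets $\{x\in X_k:\max_j|z_{kj}(x)|\leq\epsilon\}$ lie in $T$. Let $W$ be the union of the affinoids $\{x\in X_k:|z_{kj}(x)|\geq\epsilon\}$. Then $X=T\cup W$, and both $W$ and $T\cap W$ are compact domains disjoint from $Z$. The Mayer--Vietoris sequence gives (1).
\end{proof}

We will prove the two bounds in (2) by making two different choices of $T$. We may assume that $Z$ is not empty.

\begin{prop}\label{upper}
For large $b$, we have $\HH^i(X,\FF\otimes\LL_b)=0$ for all perverse $\FF\in\DD_h$ and all $i>\dim Z$.
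\end{prop}

\begin{proof}
Let $\mathfrak X$ be an admissible formal model of $X$, and let $\mathfrak Z\subseteq\mathfrak X$ be the schematic closure of $Z$. It is defined by an ideal $\mathcal I$ of finite type \cite{bl}, and its underlying space is noetherian of dimension $\dim Z$. Let $T\subseteq X$ be the locus where the local generators of $\mathcal I$ have absolute value $\leq|p|$. It is a compact domain and a neighbourhood of $Z$. By proposition \ref{localization}, it is enough to show that $\HH^i(T,\GG)=0$ for every perverse $\GG$ and $i>\dim Z$.

Consider the specialization morphism $\mathrm{sp}$ from the rigid \'etale site of $T$ to the Zariski site of $\mathfrak X$. The inverse image of an affine open subset is affinoid, so $\R^j\mathrm{sp}_\ast\GG=0$ for $j>0$ by (D). The inverse image of $\mathfrak X-\mathfrak Z$ is empty, so all the sheaves $\R^j\mathrm{sp}_\ast\GG$ are supported on $\mathfrak Z$. We conclude by the Leray spectral sequence and Grothendieck's vanishing theorem on $\mathfrak Z$.
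\end{proof}

\begin{lem}\label{tube}
Let $X$ be an affinoid, and let $Z\subseteq X$ be a closed subspace of dimension $s$, defined by $z_1,\ldots,z_m$. There exist $g_1,\ldots,g_s\in\OO(X)$ such that, for all small enough $\epsilon\in C^\times$, the map
$$
(g,z/\epsilon):T_\epsilon=\{|z_1|,\ldots,|z_m|\leq|\epsilon|\}\to\BB^s\times\BB^m
$$
is well defined and finite.
\end{lem}

\begin{proof}
Let $g_1,\ldots,g_s$ lift the coordinates of a finite morphism $Z\to\BB^s$, and let $x_1,\ldots,x_k$ define a closed immersion $X\to\BB^k$. Recall that a finite morphism of affinoids induces an integral map on rings of power-bounded elements, and that a morphism is finite if its reduction is \cite[6.3.4, 6.3.5]{bgr}.

On $Z$, each $g_i$ satisfies a monic equation over $\OO_C\langle x\rangle$. On $X$ the same equation holds modulo $(z_1,\ldots,z_m)$, so on a small enough $T_{\epsilon_0}$ it holds up to an error of norm less than $1$. It follows that $|g_i|\leq1$ on $T_{\epsilon_0}$.

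In the same way, each $x_j$ satisfies on $Z$ a monic equation over $\OO_C\langle g\rangle$. This equation makes sense on $T_{\epsilon_0}$, and on a smaller $T_\epsilon$ it holds up to an error of norm less than $1$. The reduction of $\OO(T_\epsilon)$ is finite over the subalgebra generated by $x$ and $z/\epsilon$. It is therefore finite over the subalgebra generated by $g$ and $z/\epsilon$.
\end{proof}

\begin{lem}\label{stein}
If $\GG$ is perverse on $\BB^s\times\BB^m$, then $\HH^i_c(\BB^s\times\BB^m_\circ,\GG)=0$ for $i<-s$.
\end{lem}

\begin{proof}
By (A) and the Leray spectral sequence for the projection to $\BB^s$, it suffices to prove the same bound on each geometric fibre. After extending $C$ and translating, we may assume that the fibre is $\{0\}\times\BB^m_\circ$.

For $0\leq k\leq s$ and $I\subseteq\{k+1,\ldots,s\}$, let $S_{k,I}\subseteq\BB^{s+m}_\circ$ be defined by $x_1=\cdots=x_k=0$ and $x_j\neq0$ for $j\in I$. We show by induction on $k$ that $\HH^i_c(S_{k,I},\GG)=0$ for $i<-k$. The case $k=s$ is what we need.

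The space $S_{0,I}$ is a product of open discs and punctured open discs, so it is an increasing union of affinoids $S_\nu$. The cohomology groups of $\mathbb D\GG$ on the $S_\nu$ are finite-dimensional, so there is no $\varprojlim^1$ term, and duality gives
$$
\HH^i_c(S_{0,I},\GG)^\vee=\HH^{-i}(S_{0,I},\mathbb D\GG)=\varprojlim\HH^{-i}(S_\nu,\mathbb D\GG).
$$
This vanishes for $i<0$ by (D). For $k>0$, the subspace $S_{k,I}$ is closed in $S_{k-1,I}$ with complement $S_{k-1,I\cup\{k\}}$, and the long exact sequence gives the induction step.
\end{proof}

\begin{prop}\label{lower}
For large $b$, we have $\HH^i(X,\FF\otimes\LL_b)=0$ for all perverse $\FF\in\DD_h$ and all $i<-\dim Z$.
\end{prop}

\begin{proof}
A lower bound that holds on all intersections of the members of a finite affinoid covering also holds on $X$. So we may assume that $X$ is affinoid and, by proposition \ref{localization}, that $Z$ is not empty. Let $s=\dim Z$, and let $\phi:T_\epsilon\to\BB^s\times\BB^m$ be a finite morphism as in lemma \ref{tube}. The complement of $\phi^{-1}(\BB^s\times\BB^m_\circ)$ in $T_\epsilon$ is a compact domain disjoint from $Z$. By the two assertions of proposition \ref{localization}, for large $b$
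$$
\RG(X,\FF\otimes\LL_b)\cong\RG(T_\epsilon,\FF\otimes\LL_b)\cong\RG_c(\BB^s\times\BB^m_\circ,\phi_\ast(\FF\otimes\LL_b)).
$$
Since $\phi_\ast(\FF\otimes\LL_b)$ is perverse, lemma \ref{stein} applies.
\end{proof}

We turn to the local terms. Let $f$ be a convergent power series in $d\geq1$ variables, with $f(0)=0$ and an isolated critical point at $0$ of Milnor number $\mu(f)$. On a small closed polydisc $P$, the form $df$ vanishes only at $0$. By propositions \ref{upper} and \ref{lower}, for large $n$ the cohomology of $\LL_{p^{-n}\kappa(f)}$ on $P$ lies in degree $d$. Let $m_n(f)$ be its dimension.

Any two small polydiscs around $0$, possibly in different coordinates, contain a third one. So by proposition \ref{localization}, changing $P$ or the coordinates changes only finitely many terms of the sequence $m_n(f)$.

\begin{prop}\label{milnor}
We have $m_n(f)=\mu(f)$ for large $n$.
\end{prop}

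\begin{proof}
Put $k=\mu(f)+1$. Every convergent series with the same $k$-jet as $f$ is obtained from $f$ by a change of coordinates. For formal changes this is finite determinacy \cite[I.2.2]{gls}, and Artin approximation \cite{artin} makes them convergent.

Let $A$ be an abelian variety of dimension $d+1$ over $C$, and choose $c\in\HH^1(A,\Qp)$ with $\omega=\omega_c\neq0$. The form $\omega$ is invariant. Let $\partial_1,\ldots,\partial_d$ be invariant vector fields spanning its kernel, and choose analytic coordinates $(x_1,\ldots,x_d,t)$ at $0$ with $\omega=dt$. Take a high power of an ample line bundle, trivialized near $0$, and let $V$ be the affine space of its sections whose $k$-jet at $0$ is that of $t-f(x)$. If the power is high enough, $V$ is not empty and surjects onto the space of $2$-jets at every point of $A-\{0\}$. Each of the two systems
$$
\sigma=0,\quad d\sigma=0\qquad\text{and}\qquad\sigma=\partial_1\sigma=\cdots=\partial_d\sigma=\det(\partial_i\partial_j\sigma)=0
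$$
defines a subset of codimension $d+2>\dim A$ in the space of $2$-jets. So a general $\sigma\in V$ satisfies neither of them at any point of $A-\{0\}$.

The hypersurface $X=\{\sigma=0\}$ is then smooth, and the zeros of $\omega_{|X}$ other than $0$ are simple. Let $N$ be their number. Near $0$, $X$ is a graph $t=\varphi(x)$, where $\varphi$ has the same $k$-jet as $f$. So $\omega_{|X}=df$ there, in suitable coordinates. Near each of the other zeros, the Morse lemma gives coordinates in which $\omega_{|X}=dq$, with $q=x_1^2+\cdots+x_d^2$. By lemma \ref{poincare} and proposition \ref{localization}, for large $n$
$$
(-1)^d\chi(X,\LL_{p^{-n}c})=m_n(f)+Nm_n(q).
$$
On the other hand, $X$ is a smooth projective variety in characteristic zero. Its analytic and algebraic \'etale cohomology agree, and therefore
$$
(-1)^d\chi(X,\LL_{p^{-n}c})=(-1)^d\chi(X,\Lambda)=\deg c_d(\Omega^1_X)=\mu(f)+N.
$$
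For $f=q$ the two equalities give $m_n(q)=1$ for large $n$. For general $f$ they then give $m_n(f)=\mu(f)$.
\end{proof}

\begin{proof}[{\bf Proof of theorem \ref{main}}]
Statement (1) is proposition \ref{localization}, and (2) follows from propositions \ref{upper} and \ref{lower}. For the last assertion take $h$ finite \'etale with $\FF\in\DD_h$, so that $Z$ is the set of zeros of $\omega_c$. Since $\FF[d]$ is perverse, (2) shows that the cohomology lies in degree $d$.

Let $T$ be a disjoint union of closed polydiscs $P_x$ centred at the points $x\in Z$. By lemma \ref{poincare}, we may take them so small that $\FF$ is constant on $P_x$ and $c=\kappa(f_x)$ there. By (1) and proposition \ref{milnor}, for large $n$
$$
\dim\HH^d(X,\FF\otimes\LL_{p^{-n}c})=\rho\sum_{x\in Z}m_n(f_x)=\rho\sum_{x\in Z}\mu_x(\omega_c).
$$
\end{proof}

\section{Some applications}

We consider first the cohomology of a tower. Let $c\in\HH^1(X,\Zp)$, and let $X_n\to X$ be the associated $\mathbb Z/p^n$-torsor. Since $\ell\neq p$, there is a canonical decomposition
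$$
\HH^i(X_n,\Zl)=\HH^i(X_{n-1},\Zl)\oplus\HH^i(X_n,\Zl)^{\new}.
$$

\begin{thm}\label{tower}
Let $X$ be a smooth compact space of pure dimension $d\geq1$. Suppose that $\omega_c$ has finitely many zeros, of total multiplicity $N$. For large $n$, the module $\HH^i(X_n,\Zl)^{\new}$ vanishes if $i\neq d$ and is free of rank $N(p^n-p^{n-1})$ if $i=d$. If $T$ is a compact domain which is a neighbourhood of the zeros, restriction to $T_n=T\times_XX_n$ is an isomorphism on new parts for large $n$.
\end{thm}

\begin{proof}
The new part of $\RG(X_n,\Zl)$ is a perfect complex, whose derived tensor product with $\Lambda$ is
$$
\bigoplus_{a\in(\mathbb Z/p^n)^\times}\RG(X,\LL_{p^{-n}ac}).
$$
The Frobenius automorphism of $\Lambda$ transforms $\LL_b$ into $\LL_{\ell b}$, and the closed subgroup generated by $\ell$ has finite index in $\Zp^\times$. So we only need to apply theorem \ref{main} to finitely many classes $ac$. For large $n$, it shows that every summand has dimension $N$, lies in degree $d$, and restricts isomorphically to $T$. The assertions follow by Nakayama's lemma.
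\end{proof}

When the zeros are simple we can also find the Galois action. Let $C=\mathbb C_p$ and suppose that $X$ is defined over a finite extension of $\Qp$. Every finite \'etale cover of $X$ is then also defined over a finite extension, so an open subgroup of $\mathrm{Gal}(\bar{\mathbb Q}_p/\Qp)$ acts on its cohomology.

\begin{thm}\label{galois}
Let $X$ be smooth and proper of pure dimension $d\geq1$, defined over a finite extension of $\Qp$. Suppose that all the zeros of $\omega_c$ are simple. For large $n$, some open subgroup of $\mathrm{Gal}(\bar{\mathbb Q}_p/\Qp)$ acts on $\HH^d(X_n,\bar{\mathbb Q}_\ell)^{\new}$ through a scalar character $\eta$, and $\eta^2$ is the $(-d)$-th power of the $\ell$-adic cyclotomic character.
\end{thm}

Thus on the new part the monodromy operator is zero and Frobenius is pure of weight $d$, so the weight-monodromy conjecture holds for it. No condition is imposed on the reduction of $X$. In contrast with \cite{scholze-perfectoid}, $X$ need not be a complete intersection, or even algebraic. The theorem gives no information about the first layers of the tower.

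\begin{proof}
We may assume that $\omega_c$ has a zero. By lemma \ref{poincare} and the Morse lemma, there are embeddings $\iota_1,\ldots,\iota_N$ of a polydisc $P$ of radius $|p|^k$, $k\geq1$, onto disjoint neighbourhoods of the zeros, with $\iota_j^\ast c=[\exp(q)]$. Here $q=x_1^2+\cdots+x_d^2$. So $\iota_j^\ast X_n$ is the torsor $P_n$ given by $y^{p^n}=\exp(q)$. By theorem \ref{tower}, for large $n$
\begin{equation}\label{restriction}
\HH^d(X_n,\bar{\mathbb Q}_\ell)^{\new}\cong\bigoplus_{j=1}^N\HH^d(P_n,\bar{\mathbb Q}_\ell)^{\new},
\end{equation}
and each summand has dimension $p^n-p^{n-1}$.

Fix such an $n$. We may assume that $\iota_j(P)$ lies in a coordinate polydisc of $X$ defined over a finite extension of $\Qp$. Approximate $\iota_j$ by a polynomial map with algebraic coefficients. A close enough approximation has the form $\iota_j\circ\gamma$, where $\gamma$ is an automorphism of $P$ close to the identity. Then $\exp(q\circ\gamma-q)$ is a $p^n$-th power, so the pull-back of $X_n$ is still isomorphic to $P_n$. This isomorphism of finite \'etale covers descends to a finite extension. Hence \eqref{restriction} can be made equivariant for an open subgroup of the Galois group.

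For $0<a<p^n$ prime to $p$, the map $(x,y)\mapsto(\sqrt a\,x,y^a)$ is an automorphism of $P_n$. These maps permute transitively the eigenspaces of the faithful characters of $\mu_{p^n}$ in $\HH^d(P_n,\bar{\mathbb Q}_\ell)$, which are therefore lines. An open subgroup of the Galois group commutes with these maps and with $\mu_{p^n}$, so it acts on all the lines through the same character $\eta$. Finally, Poincar\'e duality on $X_n$ restricts to a perfect pairing on the new part with values in $\bar{\mathbb Q}_\ell(-d)$, which determines $\eta^2$.
\end{proof}

\bigskip

Our last application is to abeloid varieties.

\begin{thm}\label{generic}
Let $A$ be an abeloid variety over $C$, and let $\FF\in\DD^b_{zc}(A)$ be perverse. The proportion of classes $c\in\HH^1(A,\Zp)/p^n$ such that
$$
\HH^i(A,\FF\otimes\LL_{p^{-n}c})=0\quad\text{for all }i\neq0
$$
tends to $1$ as $n\to\infty$. Moreover, $\chi(A,\FF)\geq0$.
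\end{thm}

We may assume that $g=\dim A$ is positive. We need two lemmas, both of them rigid versions of well-known algebraic statements.

\begin{lem}\label{sard}
Let $h:Y\to A$ be proper, with $Y$ smooth. There is a non-zero polynomial function $\Delta:\HH^1(A,\Qp)\to C$ such that $Z_h(c)$ is finite whenever $\Delta(c)\neq0$.
\end{lem}

\begin{proof}
Let $\PP\cong\PP^{g-1}$ be the space of lines in $\HH^0(A,\Omega^1)$. Let $R\subseteq Y\times\PP$ be the closed analytic set of pairs $(y,[\omega])$ such that $h^\ast\omega$ vanishes at $y$, and let $R'$ be its image in $A\times\PP$. We claim that $\dim R'\leq g-1$.

In characteristic zero, the image of a reduced irreducible space under a proper map has dimension equal to the generic rank of the differential. Let $R_0$ be an irreducible component of $R$, and $S$ its image in $A$. At a general point $(y,[\omega])$ of $R_0$, the map $R_0\to S$ is a submersion of smooth spaces. So the image of $dh_y$ contains the tangent space of $S$ at $h(y)$, and $\omega$ vanishes on this tangent space. A dense open subset of $R_0$ therefore maps into the projectivized conormal bundle of the smooth locus of $S$. That bundle is empty or has dimension $g-1$, which proves the claim.

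Since $R'\to\PP$ is proper, its fibres are finite outside a closed analytic subset of dimension at most $g-2$. This subset is algebraic, so some non-zero homogeneous polynomial vanishes on it. Let $\Delta$ be the composition of this polynomial with $c\mapsto\omega_c$. It is not zero, because the forms $\omega_c$ span $\HH^0(A,\Omega^1)$.
\end{proof}

\begin{lem}\label{euler}
If $X$ is proper, $\FF\in\DD^b_{zc}(X)$ and $b\in\HH^1(X,\Qp)$, then $\chi(X,\FF\otimes\LL_b)=\chi(X,\FF)$.
\end{lem}

\begin{proof}
Both sides are additive in $\FF$, and we use induction on the dimension of the support. We may assume that $\FF$ is the extension by zero of a local system on a smooth connected Zariski locally closed subset $S$, with finite monodromy group $G$. By Artin induction for Brauer characters, we may also assume that this local system is induced from a character of a cyclic subgroup $\Gamma\subseteq G$ of order prime to $\ell$.

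The $G$-cover of $S$ extends to a finite normal cover of the closure of $S$ \cite{hansen}. Let $Y$ be an equivariant resolution of it \cite{temkin}, and $h:Y\to X$ the induced map. Outside a subset of smaller dimension, $\FF$ agrees with the $\theta$-isotypic part of $\R h_\ast\Lambda$ for some character $\theta$ of $\Gamma$. So it is enough to treat this isotypic part.

Let $X'\to X$ be a $\mathbb Z/p^m$-torsor from which $\LL_b$ is obtained by a character, and put $Y'=Y\times_XX'$. An element $(\gamma,\sigma)\in\Gamma\times\mathbb Z/p^m$ with $\sigma\neq0$ has no fixed points on the smooth proper space $Y'$. By the K\"unneth formula and Poincar\'e duality, its alternating trace on $\HH^\ast(Y',\Ql)$ is the intersection number of its graph with the diagonal, which is zero. Hence the Euler characteristic of the $(\theta,\psi)$-isotypic part does not depend on the character $\psi$ of $\mathbb Z/p^m$. The group has order prime to $\ell$, so the same holds with coefficients in $\Lambda$.
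\end{proof}

\begin{proof}[{\bf Proof of theorem \ref{generic}}]
Choose $h$ with $\FF\in\DD_h$, and let $\Delta$ be as in lemma \ref{sard}. The zeros of $\Delta$ form a closed subset of Haar measure zero in $\HH^1(A,\Zp)$. Given $\delta>0$, choose a compact open subset $K$ of its complement, of measure greater than $1-\delta$.

Apply theorem \ref{main}(2) at each point of $K$, with $E=\HH^1(A,\Qp)$. By compactness, there is a single $n_0$ such that $\FF\otimes\LL_{p^{-n}c}$ has cohomology only in degree $0$ for all $c\in K$ and $n\geq n_0$. The image of $K$ in $\HH^1(A,\Zp)/p^n$ has proportion greater than $1-\delta$, which proves the first assertion. For any such $c$ and $n$, lemma \ref{euler} gives
$$
\chi(A,\FF)=\dim\HH^0(A,\FF\otimes\LL_{p^{-n}c})\geq0.
$$
\end{proof}

\end{document}
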